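\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[A power lower bound for the number of nodal domains]{A power lower bound for the number of nodal domains on surfaces with an isometric involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact negatively curved surface with an orientation-reversing isometric involution having fixed points, a density one subsequence of any even or odd eigenbasis has at least $c\lambda^{1/4}$ nodal domains, $\lambda$ being the eigenvalue. Jung and Zelditch showed that this number tends to infinity, and Zelditch obtained the rate $(\log\lambda)^{1/6-\epsilon}$. Our bound holds along every quantum ergodic sequence of even or odd eigenfunctions. In particular it holds for all Hecke--Maass cusp forms on the modular surface, where the known bound was $\lambda^{1/12-\epsilon}$. We also obtain a power saving in the number of exceptional eigenfunctions. With no dynamical hypothesis, we find $\lambda^{1/4-\epsilon}$ nodal domains along a subsequence on every compact surface with such an involution, and along a density one subsequence of the Dirichlet eigenfunctions of every smooth bounded plane domain.
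\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a connected oriented $C^\infty$ Riemannian surface without boundary, and let $\phi$ be a real eigenfunction,
\[
\Delta\phi=-\lambda_\phi\,\phi,\qquad \|\phi\|_{L^2(M)}=1 .
\]
Write $N(\phi)$ for the number of its nodal domains, the components of $\{\phi\ne0\}$. The subject of this article is the growth of $N(\phi)$ on surfaces with a reflection symmetry. The main result, Theorem \ref{main}, replaces the conclusion $N(\phi_j)\to\infty$ of Jung and Zelditch \cite{JZ} by a power of the eigenvalue. As in their work, the nodal domains come from sign changes along a curve, and we begin with those.

For a continuous real function $u$ on an arc $\beta$, let $S_\beta(u)$ be the supremum of those $n$ for which there are points $p_0<\dots<p_n$ of $\beta$ with $u(p_{l-1})u(p_l)<0$ for all $l$. If $S_\beta(u)=n<\infty$, then $\beta$ divides into $n+1$ intervals, on each of which $u\ge0$ or $u\le0$. Arcs always have positive length, and $\nu$ denotes a unit normal. A closed curve is called \emph{asymmetric} if it has zero measure of microlocal reflection symmetry in the sense of \cite[Definition 1]{TZ}.

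\begin{theorem}\label{asym}
Let $(M,g)$ be compact, without conjugate points and with ergodic geodesic flow. Let $H$ be an asymmetric closed curve and $\{\phi_j\}$ an orthonormal eigenbasis. There is a set $\mathcal A\subset\mathbb N$ of density one such that for every arc $\beta\subset H$, with some $c_\beta>0$,
\[
S_\beta(\phi_j)\ge c_\beta\lambda_{\phi_j}^{1/4},\qquad
S_\beta(\partial_\nu\phi_j)\ge c_\beta\lambda_{\phi_j}^{1/4}
\]
for all large $j\in\mathcal A$.
\end{theorem}

Both hypotheses on $g$ hold in negative curvature. In that setting it is shown in \cite{JZ} that the two quantities tend to infinity.

\subsection{Sign changes along the fixed set of an involution}

By a \emph{reflection} we mean an orientation-reversing isometric involution $\sigma$ with $\Fix(\sigma)\neq\emptyset$. Its fixed set is a disjoint union of geodesics, which need not separate $M$. For an arc $\beta\subset\Fix(\sigma)$, put $n_\beta(\phi)=S_\beta(\phi)$ if $\phi$ is even under $\sigma$, and $n_\beta(\phi)=S_\beta(\partial_\nu\phi)$ if $\phi$ is odd. In the odd case $n_\beta(\phi)$ is a lower bound for the number of singular points on $\beta$, that is, points where $\phi=d\phi=0$.

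Put $h=\lambda_\phi^{-1/2}$. A sequence of eigenfunctions with $h\to0$ is \emph{quantum ergodic} if
\begin{equation}\label{QE}
\langle\Op_h(b)\phi,\phi\rangle\to\frac1{2\pi\Area(M)}\int_{S^*M}b\qquad\text{for all }b\in C_c^\infty(T^*M),
\end{equation}
the integral being taken with respect to Liouville measure.

\begin{theorem}\label{sym}
Let $(M,g)$ be complete, of finite area and without conjugate points. Let $\sigma$ be a reflection and $\beta\subset\Fix(\sigma)$ an arc. There is $c_\beta>0$ such that all but finitely many members of any quantum ergodic sequence of even or odd eigenfunctions satisfy
\[
n_\beta(\phi)\ge c_\beta\lambda_\phi^{1/4}.
\]
\end{theorem}

\subsection{Lower bounds for the number of nodal domains}

Courant's theorem gives $N(\phi)=O(\lambda_\phi)$. There is no growing lower bound in general, as the examples of Stern and Lewy on the sphere show. Ghosh, Reznikov and Sarnak \cite{GRS} introduced the use of a reflection to turn sign changes into nodal domains. Jung and Zelditch \cite{JZ} used this to prove that $N\to\infty$ along a density one subsequence of even or odd eigenfunctions in negative curvature. Jang and Jung \cite{JJ} obtained the same conclusion along every quantum ergodic sequence. To our knowledge, the best rate available for general negatively curved metrics is the following.

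\begin{theorem}[Zelditch \cite{Zlog}]
On a compact negatively curved surface with a reflection, for each $\kappa<1/6$, a density one subsequence of any even or odd orthonormal eigenbasis satisfies $N(\phi)\ge c(\log\lambda_\phi)^\kappa$.
\end{theorem}

Powers of the eigenvalue have been obtained in arithmetic settings. For even Hecke--Maass cusp forms on $SL_2(\mathbb Z)\backslash\mathbb H$, the exponent $1/24-\epsilon$ is proved in \cite{GRS} under the Lindel\"of hypothesis, and Jung \cite{J} proved $1/16-\epsilon$ for almost all forms. Both were recently superseded.

\begin{theorem}[Zenz \cite{Ze}]
Every real even Hecke--Maass cusp form for $SL_2(\mathbb Z)$ satisfies $N(\phi)\ge c_\epsilon\lambda_\phi^{1/12-\epsilon}$.
\end{theorem}

Our main theorem has a larger exponent and uses no arithmetic.

\begin{theorem}\label{main}
Let $(M,g)$ be a compact surface with a reflection. Assume that it is negatively curved or, more generally, that it has no conjugate points and has ergodic geodesic flow. There is $c>0$ such that for any orthonormal eigenbases $\{\phi_j\}$ of $L^2_{even}(M)$ and $\{\psi_j\}$ of $L^2_{odd}(M)$,
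\[
N(\phi_j)\ge c\,\lambda_{\phi_j}^{1/4},\qquad N(\psi_j)\ge c\,\lambda_{\psi_j}^{1/4}
\]
for all $j$ in a set of density one. The same bound holds for all but finitely many members of any quantum ergodic sequence of even or odd eigenfunctions.
\end{theorem}

Theorem \ref{sym} and arithmetic quantum unique ergodicity \cite{L,So} give a statement with no exceptional set.

\begin{corollary}\label{arith}
Every real Hecke--Maass cusp form for $SL_2(\mathbb Z)$, even or odd, has at least $c\lambda_\phi^{1/4}$ nodal domains, with $c>0$ an absolute constant.
\end{corollary}

We do not remove the exceptional set for general negatively curved metrics, and we do not reach the order $\lambda_\phi^{1/2}$ expected for $n_\beta(\phi)$. We can show that eigenfunctions with few nodal domains are polynomially rare. Recall that the number of eigenvalues up to $\lambda$ is of order $\lambda$.

\begin{theorem}\label{exc}
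Let $(M,g)$ be compact and negatively curved, with a reflection, and let $\{\phi_j\}$ be an orthonormal eigenbasis of $L^2_{even}(M)$ or of $L^2_{odd}(M)$. Then for all $R\ge1$ and $\lambda\ge2$,
\begin{equation}\label{count}
\#\{j:\ \lambda_{\phi_j}\le\lambda,\ N(\phi_j)\le R\}\le CR\,\lambda^{3/4}(\log\lambda)^2 .
\end{equation}
\end{theorem}

\subsection{Results without ergodicity}

Hoffmann-Ostenhof asked whether there is always some sequence of eigenfunctions with $N\to\infty$; see \cite{JZ}. For surfaces with boundary, a positive answer was given in \cite{JZ2} for non-positive curvature and concave boundary, and by Hezari \cite{He} for ergodic billiards. The method used for Theorem \ref{exc} answers the question for two classes with no condition on the dynamics.

\begin{theorem}\label{general}
\emph{(a)} Let $(M,g)$ be any compact surface with a reflection. Every orthonormal eigenbasis of $L^2_{even}(M)$ satisfies
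\[
\limsup_{j\to\infty}\ N(\phi_j)\,\lambda_{\phi_j}^{-1/4}(\log\lambda_{\phi_j})^2>0 .
\]
\emph{(b)} Let $\Omega\subset\R^2$ be a bounded domain with $C^\infty$ boundary. Every orthonormal basis of Dirichlet eigenfunctions satisfies \eqref{count}. In particular, for each $\epsilon>0$, we have $N(\phi_j)\ge\lambda_{\phi_j}^{1/4-\epsilon}$ on a set of density one.
\end{theorem}

\subsection{The method and its sources}

Quantum ergodicity forces a negative correlation between values of $\phi$ on $\beta$ at a suitable distance of order $h$. This idea is due to Jang and Jung \cite{JJ}, and was made quantitative by Jung and Young \cite{JY}. As in Zenz's counting argument \cite{Ze}, the negative contribution must come from within $O(h)$ of the sign changes. Zenz bounds that contribution by the sup norm, for which no power saving is known on a general surface.

The new ingredient is Proposition \ref{nonconc}. It says that, after averaging over a wavelength, an eigenfunction has little $L^2$ mass on \emph{any} subset of the curve of length $\delta h^{1/2}$, when $\delta$ is small. Such a set can contain about $\delta h^{-1/2}$ wavelengths, which accounts for the exponent. The proof uses the wave kernel only up to a large fixed time. It is a $TT^*$ argument on a set of small measure, of the kind used by Bourgain, by Sogge \cite{S2} and by Xi and Zhang \cite{XZ} for critical $L^p$ norms. The averaging suppresses tangential directions, as do the weights in \cite{CTZ,Ze}.

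Theorems \ref{exc} and \ref{general} rest instead on the comparison of $\int|u|$ with $|\int u|$ used in \cite{GRS,JZ}. We carry it out on all dyadic scales, with new lower bounds for $\int|u|$.

\section{Non-concentration of eigenfunctions along a curve}\label{sec:nc}

From now on $\mu=h^{-1}$ is the square root of the eigenvalue. Let $\gamma:I\to M$ be a smooth unit speed arc. Here $I$ is a compact interval, always taken so short that $\gamma(I)$ lies in a small convex ball, and we identify $I$ with its image. The Cauchy data of $\phi$ are
\[
u^0=\phi|_I,\qquad u^1=h\,\partial_\nu\phi|_I .
\]
We write $u$ for either of them. When $I\subset\Fix(\sigma)$, we take $u=u^0$ for even $\phi$ and $u=u^1$ for odd $\phi$; the other one vanishes.

\subsection{The smoothed spectral projection}

Fix an even Schwartz function $\rho\ge0$ with $\rho\ge1$ on $[-1,1]$ and $\supp\hat\rho\subset[-1,1]$. For $T>0$ put
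\begin{equation}\label{F}
F(\tau)=\rho(T(\tau-\mu))+\rho(T(\tau+\mu))=\frac1{\pi T}\int\hat\rho(t/T)\cos(\mu t)\cos(\tau t)\,dt .
\end{equation}
Let $K(x,y)$ be the kernel of $F(\sqrt{-\Delta})$, which is smooth. Let $K_0$ and $K_1$ be the restrictions to $I\times I$ of $K$ and of $h^2\partial_{\nu}\partial_{\nu'}K$, the prime referring to the second variable. Since $F\ge0$ and $F(\mu)\ge1$, the spectral theorem gives $|\langle\phi,f\rangle|^2\le\langle F(\sqrt{-\Delta})f,f\rangle$ for $f\in C_c^\infty(M)$. Letting $f$ tend to a single or double layer on $I$, we obtain
\begin{equation}\label{bessel}
\Big|\int_Iu^iw\,ds\Big|^2\le\iint K_i(s,s')w(s)w(s')\,ds\,ds'
\end{equation}
for real $w\in L^2(I)$ and $i=0,1$.

We recall the Hadamard parametrix; see \cite{Be} and \cite[Chapters 2--3]{S}. Suppose that $M$ is complete and has no conjugate points, and let $d$ be the distance on its universal cover. There, for $|t|\le T$, the kernel of $\cos(t\sqrt{-\Delta})$ is a finite sum $\sum_{k\ge0}w_k(x,y)E_k(t,d(x,y))$ plus a $C^2$ remainder. The $w_k$ are smooth and $w_0(x,x)=1$. The distribution $E_k(t,r)$ is a constant multiple of $|t|(t^2-r^2)_+^{k-3/2}$. Equivalently, it is the radial kernel on $\R^2$ with Fourier multiplier $D^k\cos(t\tau)$, where $\tau=|\xi|$ and $D=-(2\tau)^{-1}\partial_\tau$.

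Sum over deck transformations $\alpha$ and use \eqref{F}. Near $I\times I$ this gives
\begin{equation}\label{had}
K(x,y)=\sum_\alpha\sum_kw_k(x,\alpha y)\,G_k(d(x,\alpha y))+O_T(1),
\end{equation}
where
\[
G_k(r)=\frac1{2\pi}\int_0^\infty (D^kF)(\tau)J_0(\tau r)\,\tau\,d\tau .
\]
The error is bounded in $C^2$. By finite propagation speed, $\alpha$ runs over a finite set depending on $T$ but not on $\mu$. On an arbitrary compact surface, \eqref{had} holds for small $T$ with only the term $\alpha=\mathrm{id}$.

For $k\ge1$ and $\tau\ge0$ we have $|D^kF(\tau)|\le C_T\mu^{-1}(1+|\tau-\mu|)^{-10}$. Hence $G_k^{(l)}=O_T(\mu^l)$ for $l\le2$, and $G_k'(r)=O_T(\mu^2r)$. Second derivatives of $d$ are $O(1/d)$ near the diagonal. It follows that \emph{the terms with $k\ge1$ contribute $O_T(1)$ to both $K_0$ and $K_1$}.

For $G=G_0$, put $a=\frac1{2\pi}\int\rho$. Then, for $r$ in a bounded set,
\begin{equation}\label{G}
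\mu^{-l}G^{(l)}(r)=\frac{a\mu}TJ_0^{(l)}(\mu r)+O_T\big(1+(\mu r)^{1/2}\big),\qquad l=0,1,2 .
\end{equation}
Indeed, the range $|\tau-\mu|>\mu/2$ is negligible. Since $J_0(z)$ and its derivatives are $O((1+z)^{-1/2})$, in the remaining range
\[
\big|(\tau/\mu)^{l+1}J_0^{(l)}(\tau r)-J_0^{(l)}(\mu r)\big|\le C|\tau-\mu|\big(\mu^{-1}+r(1+\mu r)^{-1/2}\big),
\]
and \eqref{G} follows. We also record that
\begin{equation}\label{G'}
\frac{G'(r)}r=-\frac1{2\pi}\int_0^\infty F(\tau)\frac{J_1(\tau r)}{\tau r}\,\tau^3d\tau,
\qquad \Big|\frac{J_1(z)}z\Big|\le C(1+z)^{-3/2}.
\end{equation}

In the rest of this section, constants without the subscript $T$ are independent of $T$.

\begin{lemma}\label{kernel}
Let $M$ be complete and without conjugate points, and let $T\ge1$. With $r=|s-s'|$ and $d=d(\gamma(s),\gamma(s'))$,
\[
K_0=\frac{a\mu}TJ_0(\mu d)+O_T(\mu^{1/2}),\qquad
|K_1|\le\frac{C\mu}T(1+\mu r)^{-3/2}+C_T\mu^{1/2}.
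\]
\end{lemma}

\begin{proof}
For $\alpha\neq\mathrm{id}$ the distance $d(x,\alpha y)$ is smooth and bounded below, so by \eqref{G} these terms contribute $O_T(\mu^{1/2})$ to $K_0$ and $K_1$. In the identity term, $d$ is comparable to $r$ and $w_0=1+O(r)$. Thus \eqref{G} gives the formula for $K_0$.

In $K_1$, the terms in which a derivative falls on $w_0$ are $O_T(1)$. What remains is
\begin{equation}\label{K1}
h^2w_0\big(G''(d)\,\partial_\nu d\,\partial_{\nu'}d+G'(d)\,\partial_\nu\partial_{\nu'}d\big).
\end{equation}
The geodesic from $\gamma(s)$ to $\gamma(s')$ meets $\gamma$ at angles $O(r)$, so $\partial_\nu d$ and $\partial_{\nu'}d$ are $O(r)$. By \eqref{G}, the first summand is $O_T(\mu^{1/2})$. The second is at most $Ch^2|G'(d)|/d$, and \eqref{G'} bounds it as required.
\end{proof}

\subsection{Averaging over a wavelength}

Let $\chi$ be the convolution of $\frac1{2\pi}1_{[-\pi,\pi]}$ with a smooth even probability density supported in $[-\frac12,\frac12]$. Then $\chi$ is a smooth even probability density supported in $[-4,4]$. Put
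\[
Au(s)=\int\chi(\theta)u(s+h\theta)\,d\theta,\qquad m(\xi)=\int\chi(\theta)e^{i\theta\xi}\,d\theta .
\]
The operator $A=m(hD_s)$ preserves positivity. Its symbol $m$ is real, even, Schwartz and real analytic, with $m(0)=1$ and $m(\pm1)=0$. Fix a compact interval $I'$ in the interior of $I$, and take $\mu$ so large that $Au$ is defined near $I'$.

\begin{proposition}\label{nonconc}
Let $M$ be complete and without conjugate points. For every $T\ge1$ and every measurable $E\subset I'$,
\[
\int_E|Au|^2ds\le\frac CT+C_T\,\mu^{1/2}|E| .
\]
\end{proposition}

\begin{proof}
Let $\tilde K_i$ be obtained from $K_i$ by applying $A$ in both variables. We claim that on $I'\times I'$
\begin{equation}\label{Kt}
|\tilde K_i(s,s')|\le\frac{C\mu}T(1+\mu r)^{-3/2}+C_T\mu^{1/2}.
\end{equation}
A bound of this form is preserved by $A$, up to an absolute constant. So the case $i=1$ follows from Lemma \ref{kernel}. For $i=0$ it suffices to estimate the average of $J_0(\mu d)$ in $s$ alone, and we may suppose $r\ge10h$.

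We have $\partial_sd=\pm1+O(r^2)$, the sign being that of $s-s'$. Hence for $|\theta|\le4$,
\[
\mu\,d(\gamma(s+h\theta),\gamma(s'))=\mu d\pm\theta+O(r^2).
\]
Insert this into $J_0(z)=(2/\pi z)^{1/2}\cos(z-\pi/4)+O(z^{-3/2})$. Because $m(\pm1)=0$, the function $\cos(\mu d\pm\theta-\pi/4)$ integrates to zero against $\chi(\theta)$. The average is therefore $O((\mu r)^{-3/2}+(\mu r)^{-1/2}r^2)$. Multiplying by $a\mu/T$ proves \eqref{Kt}.

Now let $w\in L^2(E)$ be real. Apply \eqref{bessel} to $Aw$, and then use \eqref{Kt} and Schur's test:
\[
\Big|\int_E(Au)w\Big|^2\le\iint_{E\times E}\tilde K_i(s,s')\,w(s)w(s')\le\Big(\frac CT+C_T\mu^{1/2}|E|\Big)\|w\|_{L^2}^2 .
\]
The proposition follows by duality.
\end{proof}

\section{Kuznecov bounds on short intervals}

This section is needed only for Theorems \ref{exc} and \ref{general}. We begin with the upper bound in the Kuznecov formula \cite{Zk}, in a form that is uniform over intervals.

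\begin{lemma}\label{kuz}
Let $M$ be any compact surface and $I$ a short geodesic arc. Let $\phi_j$ be orthonormal eigenfunctions with eigenvalues $\mu_j^2$, and let $u_j=u_j^i$ with $i\in\{0,1\}$ fixed. For $\mu\ge2$ and every interval $J\subset I$,
\begin{equation}\label{kz}
\sum_{|\mu_j-\mu|\le1}\Big|\int_Ju_j\,ds\Big|^2\le C|J|,\qquad
\sum_{|\mu_j-\mu|\le1}\|u_j\|_{L^2(I)}^2\le C\mu^2 .
\end{equation}
\end{lemma}

\begin{proof}
Complete the $\phi_j$ to a basis. Fix a small $T\le1$, so that $F\ge1$ on $[\mu-1,\mu+1]$. We have
\begin{equation}\label{expand}
K_i(s,s')=\sum_jF(\mu_j)(\mu_j/\mu)^{2i}u_j(s)u_j(s').
\end{equation}
On a geodesic, $d=r$ and $\partial_\nu d=\partial_{\nu'}d=0$. So \eqref{had} and \eqref{K1} give
\begin{equation}\label{geod}
K_0=w_0G(r)+O(1),\qquad K_1=w_0\,q\,h^2G'(r)/r+O(1),
\end{equation}
where $q=\partial_\nu\partial_{\nu'}(d^2/2)$ is smooth. In particular $K_i(s,s)=O(\mu)$, which is more than enough for the second bound.

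The functions $J_0(z)$ and $J_1(z)/z$ have bounded primitives. By the definition of $G$ and by \eqref{G'}, the functions $G(r)$ and $h^2G'(r)/r$ therefore have primitives bounded uniformly in $\mu$. One integration by parts gives $\int_JK_i(s,s')\,ds'=O(1)$. Integrating over $s\in J$ and using \eqref{expand} proves the first bound.
\end{proof}

The next lemma uses the dyadic decomposition of Rademacher and Menshov.

\begin{lemma}\label{dyadic}
Let $u_j$ be continuous real functions on a compact interval $I$ which satisfy \eqref{kz}. Then for $R\ge1$,
\[
\sum_{|\mu_j-\mu|\le1,\ S_I(u_j)\le R}\|u_j\|_{L^1(I)}^2\le CR(\log\mu)^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal D_k$ be the partition of $I$ into $2^k$ equal intervals, and let $\ell=\lceil2\log_2\mu\rceil$. Any subinterval of $I$ can be partitioned into at most two members of each $\mathcal D_k$, $0\le k\le\ell$, together with at most two intervals of length $\le2^{-\ell}|I|$.

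If $S_I(u)\le R$, apply this to each of the at most $2R$ intervals on which $u$ keeps its sign. On every resulting piece $\int|u|=|\int u|$, so by Cauchy--Schwarz
\[
\|u\|_{L^1}\le(4R)^{1/2}\Big[\sum_{k=0}^\ell\Big(\sum_{J\in\mathcal D_k}\Big|\int_Ju\Big|^2\Big)^{1/2}+(2^{-\ell}|I|)^{1/2}\|u\|_{L^2}\Big].
\]
Consequently
\[
\|u\|_{L^1}^2\le4R(\ell+2)\Big[\sum_{k=0}^\ell\sum_{J\in\mathcal D_k}\Big|\int_Ju\Big|^2+\mu^{-2}|I|\,\|u\|^2_{L^2}\Big].
\]
The intervals on the right do not depend on $u$. By \eqref{kz}, the sum of the last bracket over $j$ is at most $C(\ell+2)|I|$.
\end{proof}

\section{Quantum ergodic restriction and correlations}

Fix a smooth $f\not\equiv0$ with $0\le f\le1$, supported in the interior of $I'$. For fixed $t\in\R$ and small $h$, put $v=Au$ and
\[
Q_h(t)=\int f(s)\,v(s)\,v(s+ht)\,ds .
\]
This is the quadratic form of $Afe^{ithD_s}A$, and it is real. The symbol calculus \cite{Zw} therefore gives
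\begin{equation}\label{Qsym}
Q_h(t)=\big\langle\Op_h\big(f(s)m(\xi)^2\cos t\xi\big)u,u\big\rangle+O(h)\|u\|_{L^2(I)}^2 .
\end{equation}
Here $\Op_h$ is the Weyl quantization, cut off on both sides by a real function which is supported inside $I$ and equals $1$ on $I'$. For $i=0,1$ define
\[
W_i(t)=\int_{-1}^1m(\xi)^2(1-\xi^2)^{i-1/2}\cos(t\xi)\,d\xi .
\]

\begin{proposition}\label{corr}
Let $u=u^i$. There is a constant $c_1>0$ such that for every $t$,
\[
Q_h(t)\to c_1W_i(t)\int f\,ds
\]
in each of the following cases.
\begin{enumerate}
\item The setting of Theorem \ref{asym}, with $I\subset H$, along a density one subsequence that does not depend on $I$.
\item The setting of Theorem \ref{sym}, with $I\subset\Fix(\sigma)$, along any quantum ergodic sequence of even $(i=0)$ or odd $(i=1)$ eigenfunctions.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We use the restriction theorem of Toth and Zelditch \cite{TZ}, stated for both kinds of data in \cite[\S3]{JZ}. It gives a density one subsequence along which
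\[
\langle\Op_h(b)u^i,u^i\rangle_{L^2(H)}\to c_1\int_H\int_{-1}^1b\,(1-\xi^2)^{i-1/2}d\xi\,ds
\]
for all symbols $b$ of order zero. Taking $b=1$ shows that the error in \eqref{Qsym} tends to zero, and the claim follows.

(2) For compact $M$ this is a consequence of the theorem of Christianson, Toth and Zelditch \cite{CTZ}. Since we also need the non-compact case, we give a local version of their argument.

In Fermi coordinates $(s,y)$ along $I$, with dual variables $(\xi,\eta)$, we have $\sigma(s,y)=(s,-y)$ and $g=\kappa^2ds^2+dy^2$. Here $\kappa$ is even in $y$ and $\kappa(s,0)=1$. The function $\Phi=\kappa^{1/2}\phi$ has the same Cauchy data as $\phi$, and it satisfies
\[
h^2\partial_y^2\Phi+L\Phi=0,\qquad L=1+h^2\partial_s\kappa^{-2}\partial_s+h^2V,
\]
with $V$ smooth and real. Eigenfunctions are locally $O(h^\infty)$ microlocally away from $S^*M$. So \eqref{QE} also applies to compactly supported operators that are pseudodifferential in $s$ and differential in $y$. In particular, $Y(y)=\sum_{l=0}^2\|(h\partial_y)^l\Phi(\cdot,y)\|_{L^2(I)}^2$ satisfies
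\begin{equation}\label{strip}
\limsup_{h\to0}\int_{-\epsilon}^\epsilon Y(y)\,dy\le C\epsilon .
\end{equation}
The fundamental theorem of calculus in $y$ gives $h\|u\|^2_{L^2(I)}\le(1+h/\epsilon)\int_0^\epsilon Y$. Since $\epsilon$ is arbitrary, $h\|u\|^2_{L^2(I)}\to0$.

Let $b=f(s)m(\xi)^2(1-\xi^2)^{i-1}\cos t\xi$. This is a Schwartz function, because $m(\pm1)=0$. Put $B=\Op_h(b)$ and
\[
e(y)=\langle Bh\partial_y\Phi,h\partial_y\Phi\rangle+\Re\langle BL\Phi,\Phi\rangle ,
\]
with inner products in $L^2(I,ds)$. At $y=0$ one of the two terms vanishes by parity, and comparison with \eqref{Qsym} gives $e(0)=Q_h(t)+o(1)$. The equation for $\Phi$ yields
\[
e'(y)=\Re\langle h^{-1}[L,B]\Phi,h\partial_y\Phi\rangle+\Re\langle B(\partial_yL)\Phi,\Phi\rangle ,
\]
so that $|e'|\le CY$.

Let $\omega_\epsilon$ be a smooth probability density supported in $(-\epsilon,\epsilon)$. By \eqref{strip}, we have $\limsup_{h\to0}|e(0)-\int\omega_\epsilon e\,dy|\le C\epsilon$. The principal symbol of $L$ equals $\eta^2$ on $S^*M$, so quantum ergodicity gives
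\[
\int\omega_\epsilon e\,dy\to\frac1{2\pi\Area(M)}\int_{S^*M}2\eta^2\,\omega_\epsilon(y)\,b(s,\xi).
\]
As $\epsilon\to0$, the right side tends to
\[
\frac2{\pi\Area(M)}\int_I\int_{-1}^1b\,(1-\xi^2)^{1/2}d\xi\,ds,
\]
which is the asserted limit.
\end{proof}

\begin{lemma}\label{neg}
For $i=0,1$ there is $t>0$ with $W_i(t)<0$.
\end{lemma}

\begin{proof}
$W_i$ is the Fourier transform of the continuous even function $p(\xi)=m(\xi)^2(1-\xi^2)_+^{i-1/2}$. This function is smooth near $0$. It is not smooth at $1$, since the analytic function $m$ vanishes there to finite order.

Suppose that $W_i\ge0$. Smoothness near $0$ implies that, for every $l$,
\[
\int t^{2l}e^{-\epsilon t^2}W_i(t)\,dt\to2\pi(-1)^lp^{(2l)}(0)\qquad(\epsilon\to0).
\]
By monotone convergence, all moments of $W_i$ are finite. Fourier inversion then makes $p$ smooth everywhere, a contradiction. Finally, $W_i$ is even and $W_i(0)>0$, so $t$ can be taken positive.
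\end{proof}

\section{Proof of Theorems \ref{asym} and \ref{sym}}

Choose a short arc $I\subset\beta$. In Theorem \ref{sym} we treat the even and odd members of the sequence separately. By Proposition \ref{corr} and Lemma \ref{neg}, there are $t>0$ and $\delta>0$, independent of the sequence, such that
\[
Q_h(t)\le-2\delta
\]
for all but finitely many of its members.

Let $n=S_I(u)$, which we may assume finite. Choose points $z_1,\dots,z_n$ that divide $I$ into intervals on which $u$ keeps its sign, and put
\[
E=\{s\in I':\ |s-z_l|\le(t+4)h\text{ for some }l\},\qquad |E|\le(2t+8)nh .
\]
If $[s-4h,s+(t+4)h]$ contains no $z_l$, then $v(s)v(s+ht)\ge0$, because $\chi\ge0$. So for small $h$, the integrand of $Q_h(t)$ can be negative only when both $s$ and $s+ht$ lie in $E$. By Cauchy--Schwarz and Proposition \ref{nonconc},
\[
2\delta\le\int_Ev^2\,ds\le\frac CT+C_T(2t+8)\,n\,\mu^{-1/2}.
\]
Fix $T$ with $C/T\le\delta$. Then
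\[
n\ge\frac{\delta}{(2t+8)C_T}\,\mu^{1/2}.
\]
Since $\mu^{1/2}=\lambda_\phi^{1/4}$, both theorems follow. \qed

\section{Lower bounds for $L^1$ norms of Cauchy data}

We now prove the lower bounds that will be set against Lemma \ref{dyadic}.

\subsection{Negatively curved surfaces}

We use the following theorem, which rests on the work of Dyatlov, Jin and Nonnenmacher.

\begin{theorem}[Galkowski--Zelditch \cite{GZ}]\label{GZ}
Let $H$ be a smooth curve in a compact negatively curved surface, and let $0\not\equiv b\in C_c^\infty(T^*H)$ be supported in $|\xi|<1$. There is $c>0$ such that all eigenfunctions with $h$ small satisfy
\[
\|\Op_h(b)(\phi|_H)\|_{L^2(H)}+\|\Op_h(b)(h\partial_\nu\phi|_H)\|_{L^2(H)}\ge c .
\]
\end{theorem}

\begin{proposition}\label{L1}
In the setting of Theorem \ref{exc}, let $I\subset\Fix(\sigma)$ be a short arc. Every even or odd eigenfunction with $\mu$ large satisfies $\|u\|^2_{L^1(I)}\ge c\mu^{-1/2}$.
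\end{proposition}

\begin{proof}
Let $H$ be the component of $\Fix(\sigma)$ containing $I$. Choose $b$ supported over the interior of $I'$ and in the region where $m(\xi)\neq0$. The operator $A$ is elliptic there, and $\|u\|_{L^2(H)}$ grows at most polynomially. Hence $\|\Op_h(b)u\|\le C\|v\|_{L^2(I')}+O(h^\infty)$, where $v=Au$. Theorem \ref{GZ} now gives $\|v\|^2_{L^2(I')}\ge2c_0$ for some $c_0>0$.

By Proposition \ref{nonconc}, there is $\delta>0$ such that $\int_Ev^2\le c_0$ whenever $E\subset I'$ and $|E|\le\delta\mu^{-1/2}$. By Chebyshev's inequality, this applies to
\[
E=\{s\in I':|v(s)|>\delta^{-1}\mu^{1/2}\|v\|_{L^1(I')}\}.
\]
Therefore
\[
c_0\le\int_{I'\setminus E}v^2\le\delta^{-1}\mu^{1/2}\|v\|_{L^1(I')}^2\le\delta^{-1}\mu^{1/2}\|u\|^2_{L^1(I)} .\qedhere
\]
\end{proof}

\subsection{Arbitrary metrics}

Without a curvature assumption, the same lower bound holds on average.

\begin{proposition}\label{avg}
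In the setting of Theorem \ref{general}(a), let $I\subset\Fix(\sigma)$ be a short arc, and fix a small $T$ in \eqref{F}. Then for large $\mu$,
\[
\sum_jF(\mu_j)\|u_j\|_{L^1(I)}^2\ge c\mu^{1/2}.
\]
\end{proposition}

\begin{proof}
Odd eigenfunctions vanish on $I$, so by \eqref{expand} the sum is at least $\iint_{I\times I}|K_0|$. By \eqref{geod} and \eqref{G},
\[
K_0=w_0\frac{a\mu}TJ_0(\mu r)+O\big(1+(\mu r)^{1/2}\big).
\]
We have $w_0\ge\frac12$ near the diagonal, and $\int_0^Z|J_0|\ge cZ^{1/2}$ for $Z\ge1$. Integrating only over $r\le\delta$, with $\delta$ small and $\mu\ge1/\delta$, we get
\[
\iint|K_0|\ge(c\delta^{1/2}-C\delta^{3/2})\mu^{1/2}-C .
\]
It remains to fix $\delta$ small enough.
\end{proof}

\subsection{Plane domains}

Let $\phi_j$ be orthonormal Dirichlet eigenfunctions of a smooth bounded domain $\Omega\subset\R^2$. Put $u_j=\mu_j^{-1}\partial_\nu\phi_j$ on $\partial\Omega$, with $\nu$ the outer normal.

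\begin{proposition}\label{plane}
The $u_j$ satisfy \eqref{kz} on every arc of $\partial\Omega$, and $\|u_j\|_{L^1(\partial\Omega)}^2\ge c\mu_j^{-1/2}$.
\end{proposition}

\begin{proof}
The first assertion follows from the quasi-orthogonality theorem of Barnett and Hassell \cite{BH}, and we include a proof. Let $X$ be a smooth vector field, and let $\Psi$ be real, smooth and zero on $\partial\Omega$. The divergence theorem, applied to $2(X\Psi)\nabla\Psi-(|\nabla\Psi|^2-\mu^2\Psi^2)X$, gives Rellich's identity
\begin{multline*}
\int_{\partial\Omega}(X\cdot\nu)(\partial_\nu\Psi)^2=\int_\Omega\Big(2(X\Psi)(\Delta+\mu^2)\Psi
+2\sum_{k,l}\partial_kX^l\,\partial_k\Psi\,\partial_l\Psi\\
-(\operatorname{div}X)(|\nabla\Psi|^2-\mu^2\Psi^2)\Big).
\end{multline*}
Take $X=\nu$ on $\partial\Omega$, and let $\Psi$ lie in the span of the $\phi_j$ with $|\mu_j-\mu|\le1$. Then $\|(\Delta+\mu^2)\Psi\|\le3\mu\|\Psi\|$ and $\|\nabla\Psi\|\le2\mu\|\Psi\|$, so $\|\partial_\nu\Psi\|_{L^2(\partial\Omega)}\le C\mu\|\Psi\|$. The dual inequality, applied to $1_J$, is the first bound in \eqref{kz}. The second follows from $\|u_j\|_{L^2}\le C$ and Weyl's law.

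Next take $X=x$, $\Psi=\phi_j$ and $\mu=\mu_j$. The identity becomes $\int(x\cdot\nu)u_j^2=2$, so $\|u_j\|_{L^2}^2\ge c$.

By Green's formula, $\phi_j$ is the single layer potential of $\partial_\nu\phi_j$ for the fundamental solution $\frac i4H_0^{(1)}(\mu|x-y|)$. The jump relation for its normal derivative gives
\[
u_j(x)=\frac i2\int_{\partial\Omega}\partial_{\nu_x}H_0^{(1)}(\mu|x-y|)\,u_j(y)\,ds(y),\qquad x\in\partial\Omega .
\]
For $x,y\in\partial\Omega$ and $r=|x-y|$, we have $|(x-y)\cdot\nu_x|\le Cr^2$. Also $|H_1^{(1)}(z)|\le C(z^{-1}+z^{-1/2})$. So the kernel is at most $C\mu r|H_1^{(1)}(\mu r)|\le C\mu^{1/2}$ in absolute value. We conclude that
\[
c\le\|u_j\|_{L^2}^2\le\|u_j\|_{L^\infty}\|u_j\|_{L^1}\le C\mu^{1/2}\|u_j\|_{L^1}^2 .\qedhere
\]
\end{proof}

\section{From sign changes to nodal domains}

\subsection{An embedded graph}

The following lemma is a variant of the Euler characteristic argument of \cite{GRS,JZ}. We use a graph whose vertices are nodal domains, so no information on the local structure of the nodal set is needed.

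\begin{lemma}\label{top}
Let $U$ be an open subset of a closed connected surface $\Sigma$ with Euler characteristic $e_\Sigma$. Let $\beta\subset\partial U$ be an arc with a collar $\beta\times(-1,1)\subset\Sigma$ that meets $U$ exactly in $\beta\times(0,1)$. Let $w$ be continuous on $U$, and let $p_0<\dots<p_n$ be interior points of $\beta$. Suppose that $w$ has a constant non-zero sign in $U$ near each $p_l$, and that these signs alternate. Then $\{w\ne0\}$ has at least $n/2+e_\Sigma-1$ components.
\end{lemma}

\begin{proof}
We may assume $n\ge1$. Each $p_l$ is adjacent to exactly one component of $\{w\neq0\}$; let $N'$ be the number of components that arise. In each of them choose a vertex. Join it to the adjacent points $p_l$ by arcs in that component, disjoint apart from the vertex. Join all the $p_l$ in the same way to one further vertex $o$ in $\beta\times(-1,0)$.

We obtain a connected bipartite graph embedded in $\Sigma$, with $N'+1$ vertices and $n+1$ edges. The edges occur around $o$ in the order of the $p_l$.

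The boundary walks of the faces have even lengths, with sum $2(n+1)$. A walk of length two consists of two edges that are consecutive at $o$ and end in the same component. Since the signs alternate, this can happen only at the corner between $p_n$ and $p_0$. So all walks but at most one have length at least four, and there are at most $(n+2)/2$ faces. Euler's inequality gives
\[
(N'+1)-(n+1)+\frac{n+2}2\ge e_\Sigma ,
\]
which is the claim.
\end{proof}

\begin{corollary}\label{Nn}
Let $M$ be compact with a reflection, and let $\beta\subset\Fix(\sigma)$ be an arc. Every even or odd eigenfunction satisfies $N(\phi)\ge\frac12n_\beta(\phi)-C_M$. For a Dirichlet eigenfunction of a smooth bounded plane domain and a boundary arc $\beta$, we have $N(\phi)\ge\frac12S_\beta(\partial_\nu\phi)$.
\end{corollary}

\begin{proof}
An even $\phi$ descends to the compact bordered surface $M/\sigma$, where $\{\phi\neq0\}$ has at most $N(\phi)$ components. Removing the boundary does not disconnect any of them. Apply Lemma \ref{top} with $U$ the interior of $M/\sigma$, and with $\Sigma$ obtained by capping the boundary circles with discs.

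For odd $\phi$, cut $M$ along $\Fix(\sigma)$. Let $U$ be the interior of the piece adjacent to $\beta$ on the side of $\nu$, and cap off as before. Since $\phi$ vanishes on $\Fix(\sigma)$, the components of $\{\phi\ne0\}$ in $U$ are nodal domains in $M$. Near a point of $\beta$ where $\partial_\nu\phi\ne0$, the function $\phi$ has the sign of $\partial_\nu\phi$ on that side. So Lemma \ref{top} applies again.

For a plane domain, take $U=\Omega\subset S^2$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
The statement on quantum ergodic sequences follows from Theorem \ref{sym} and Corollary \ref{Nn}.

Together, the $\phi_j$ and $\psi_j$ form an orthonormal eigenbasis of $L^2(M)$. By the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite[Chapter 15]{Zw}, it has a quantum ergodic subsequence of density one. It remains to check that each parity has positive density in this basis. Since $\Fix(\sigma)$ has measure zero, the heat kernel $p_t$ satisfies
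\[
\operatorname{Tr}(\sigma e^{t\Delta})=\int_M p_t(x,\sigma x)\,dx=o(1/t)\qquad(t\to0).
\]
By Karamata's theorem, each parity has density $\frac12$. So the excluded indices have density zero in each of the two bases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{arith}]
By the theorems of Lindenstrauss \cite{L} and Soundararajan \cite{So}, the full sequence of Hecke--Maass cusp forms satisfies \eqref{QE}. The same then holds for their normalized lifts to the smooth finite cover $\Gamma(2)\backslash\mathbb H$, on which $z\mapsto-\bar z$ is a reflection. Theorem \ref{sym} gives $n_\beta(\phi)\ge c\lambda_\phi^{1/4}$ for $\beta=[2i,3i]$ and all large $\lambda_\phi$.

The modular surface is the double of the triangle $U=\{0<\Re z<\frac12,\ |z|>1\}$ in $\mathbb H$. The proof of Corollary \ref{Nn}, with this $U$ and $\Sigma=S^2$, gives $N(\phi)\ge\frac12n_\beta(\phi)$. The finitely many remaining forms are covered by decreasing $c$.
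\end{proof}

\begin{proof}[Proof of Theorems \ref{exc} and \ref{general}(b)]
In the setting of Theorem \ref{exc}, fix a short arc $I\subset\Fix(\sigma)$. If $N(\phi_j)\le R$, then $S_I(u_j)\le CR$ by Corollary \ref{Nn}. Proposition \ref{L1} and Lemmas \ref{kuz} and \ref{dyadic} give, for large $\mu$,
\[
c\mu^{-1/2}\,\#\{j:|\mu_j-\mu|\le1,\ N(\phi_j)\le R\}\le CR(\log\mu)^2 .
\]
Summing over integers $\mu\le\sqrt\lambda$ proves \eqref{count}.

For a plane domain, divide $\partial\Omega$ into finitely many arcs. Apply Corollary \ref{Nn} and Lemma \ref{dyadic} on each of them, and use Proposition \ref{plane}. This gives the same inequality, and hence \eqref{count}. For the last assertion of (b), take $R=\lambda^{1/4-\epsilon}$ with $\epsilon<1/4$ and use Weyl's law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(a)]
Suppose that the upper limit is zero, and fix a short arc $I\subset\Fix(\sigma)$. By Corollary \ref{Nn}, we have $S_I(u_j)=o(\mu_j^{1/2}(\log\mu_j)^{-2})$. Lemmas \ref{kuz} and \ref{dyadic} then give
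\[
\sum_{|\mu_j-l|\le1}\|u_j\|_{L^1(I)}^2=o(l^{1/2})\qquad(l\to\infty).
\]
Since $F(\tau)\le C(1+|\tau-\mu|)^{-3}$ for $\tau\ge0$, summation over integers $l$ yields
\[
\sum_jF(\mu_j)\|u_j\|^2_{L^1(I)}=o(\mu^{1/2}).
\]
This contradicts Proposition \ref{avg}.
\end{proof}

\end{document}
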